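\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{ass*}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\overline g}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Completeness and incompleteness of Sobolev metrics\\ on shape space of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geodesics of Sobolev inner metrics on spaces of immersions exist for short time. Mumford conjectured that they exist for all time if the order of the metric is high. This is known for curves, and for surfaces after curvature weights are inserted into the metric. In this work the unweighted metrics are treated. It is proven that the metric defined by the $k$-th covariant derivative is complete for all $k\ge3$, for surfaces in any ambient space of bounded geometry and for three-manifolds in Euclidean space. Geodesics exist for all time, shapes can be joined by minimizing geodesics, and the distance locally bounds the Fr\'echet distance. In contrast, the metric defined by the $k$-th power of the Laplacian lets surfaces reach a branch point at finite distance for every $k$, and for $k\geq 3$ it has incomplete geodesics of class $H^k$. Complete metrics with mean curvature weights are obtained in all dimensions.
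\end{abstract}

\section{Introduction}

\subsection{Global existence of geodesics}

Let $M$ be a closed manifold of dimension $m$ and $(N,\g)$ a Riemannian manifold. An inner metric measures a deformation $h$ of an immersion $f:M\to N$ by means of the geometry $g=f^*\g$ induced by $f$. There are two standard choices of order $k$:
\[
G^\nabla_f(h,h)=\int_M\big(|h|^2+|\nabla^kh|^2\big)\vol(g),\qquad
G^\Delta_f(h,h)=\int_M\g\big((1+\Delta^k)h,h\big)\vol(g).
\]
They have the same principal symbol, and for curves they coincide. The main theorem of Harms \cite[section 5.6]{Harms} is the local well-posedness of the geodesic equation for such metrics. Mumford conjectured global existence for high order; see \cite{BMW} for the history. It will be shown that for surfaces the two metrics behave in opposite ways.

\subsection{Related work}

Local well-posedness also appears in \cite{BHM11} and was extended to fractional orders in \cite{BHM20}. For closed curves, completeness was proven by Bruveris, Michor and Mumford \cite{BMM14} and Bruveris \cite{Bru}. It was extended to curved ambient spaces in \cite{BMM23} and to fractional orders in \cite{BHeM}.

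The closest earlier work is that of Bauer, Maor and Wirth \cite{BMW}. They prove completeness for surfaces in $\R^n$ and $k\ge3$ after adding the term $|\cH|^4(|\nabla h|^2+|\nabla^2h|^2)$ to $G^\nabla$, where $\cH$ is the mean curvature. The weight gives access to the Michael--Simon inequality. They leave open whether unweighted metrics are complete. They also conjecture that complete weighted metrics exist in all dimensions, for all orders $k>m/2+1$, and for all $N$ of bounded geometry. Global existence for $G^\Delta$ is described as open in \cite{RHMC}.

\subsection{Contributions of this work}

Here $N$ has bounded geometry and $k>m/2+1$ is an integer. A metric is called \emph{fully complete} if it has the five properties listed in section~\ref{cr:th}. They include metric completeness, global well-posedness for smooth data, and existence of minimizing geodesics.

\begin{itemize}
\item $G^\nabla$ is fully complete if $m=2$, and also if $m=3$ and $N=\R^n$ (theorem~\ref{nc:main}). This is the main result. It proves Mumford's conjecture for $G^\nabla$ in these cases, for all orders $k\ge3$, and answers the question of \cite{BMW} for surfaces.
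\item In these cases the geodesic distance bounds the Fr\'echet distance on every metric ball. Such a bound was sought in \cite[section 8.4]{Harms}. It cannot hold with a global constant, since small spheres can be translated at small cost.
\item For every $m$ and $N$ the metric
\[
G^\cH_f(h,h)=G^\nabla_f(h,h)+\sum_{j=1}^{k-1}\int_M|\cH|^{2(k-j)}|\nabla^jh|^2\vol(g)
\]
is fully complete (theorem~\ref{we:th}). This proves the conjecture of \cite{BMW} for integer orders.
\item For surfaces in $\R^n$ and all $k\geq3$, the metric $G^\Delta$ is neither metrically nor geodesically complete on the space of $H^k$-immersions (theorem~\ref{la:th}). The distances induced by $G^\nabla$ and $G^\Delta$ on shape space are not equivalent, which answers a question in \cite[section 7.1]{Harms}.
\end{itemize}

Three points are not settled here. The completeness of $G^\nabla$ remains open for $m\ge4$, and for $m=3$ in curved ambient spaces. Fractional orders are not treated. The incomplete geodesic of $G^\Delta$ is of class $H^k$, and it is not claimed to have smooth initial data.

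\subsection{Content of this work}

Section~\ref{no} fixes the notation. Section~\ref{cr} reduces completeness to a bound for $\nabla h$, following the strategy of \cite{Bru,BMW}. Section~\ref{nc} proves this bound for $G^\nabla$ and is the core of this work. Sections~\ref{we} and \ref{la} treat $G^\cH$ and $G^\Delta$. Statements are referred to by the number of their section.

\section{Notation and background}\label{no}

\subsection{Basic assumptions and conventions}

\begin{ass*}
$M$ is closed and connected, of dimension $m\ge2$. $N$ is connected, of dimension $n>m$, and has bounded geometry: its injectivity radius is positive, and its curvature tensor is bounded together with all covariant derivatives. The order $k$ is an integer with $k>m/2+1$.
\end{ass*}

The covariant derivative $\nabla$ acts on tensor fields on $M$ with values in $f^*TN$. The Laplacian is $\Delta=\nabla^*\nabla$, and $\cH$ is the trace of the second fundamental form. Integrals and the $L^q$-norms $\|\cdot\|_q$ refer to $g$, and $\|h\|_G^2=G_f(h,h)$. Kato's inequality $|\nabla|B||\le|\nabla B|$ will be used freely. Along a path of immersions one has \cite[section 4.5]{Harms}
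\begin{equation}\label{dg}
\partial_tg=2\Sym\g(\nabla f_t,Tf).
\end{equation}
Partial integration gives $\|\nabla^jh\|_2^2\le\sqrt m\,\|\nabla^{j-1}h\|_2\|\nabla^{j+1}h\|_2$, and hence
\begin{equation}\label{interp}
\|\nabla^jh\|_2\le C(m,k)\,\|h\|_{G^\nabla}\qquad(0\le j\le k).
\end{equation}
Inserting positive constant coefficients, or adding nonnegative multiples of the intermediate derivatives, therefore changes $G^\nabla$ only by a bounded factor. The proofs apply to these variants as well.

\subsection{Sobolev immersions}

Fix a metric $\hat g$ on $M$ with covariant derivative $\hn$, and embed $N$ as a closed submanifold of some $\R^d$. The norms of $H^s$, $W^{s,q}$, $C^1$ and $L^q$, when written with these symbols, refer to this background. For $s>m/2+1$ let $\Imm^s$ be the Hilbert manifold of $H^s$-immersions $M\to N$, and $\Diff^s$ the group of $H^s$-diffeomorphisms of $M$. A set of immersions is called \emph{nondegenerate} if their one-jets lie in a compact set of injective one-jets.

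Multiplication $H^{s_1}\times H^{s_2}\to H^s$ is bounded if $s\le s_1,s_2$, $s_1+s_2>0$ and $s_1+s_2-s>m/2$ \cite{BH}. The Gagliardo--Nirenberg inequality reads
\begin{equation}\label{GN}
\|\hn^aU\|_{L^{2l/a}}\le C\|U\|_{L^\infty}^{1-a/l}\|U\|_{H^l}^{a/l}\qquad(0\le a\le l).
\end{equation}
For a smooth strong metric on a Hilbert manifold, the distance induces the manifold topology, minimizing curves of constant speed are geodesics, and metric completeness implies geodesic completeness \cite[VII.6, VIII.6]{Lang}.

\subsection{Moser iteration}\label{no:mo}

\begin{lem*}
Let $\omega\ge1$ be a bounded function, and assume that $\|v\|_{\kappa s}\le K(\|\nabla v\|_s+\|\omega v\|_s)$ for all Lipschitz $v\ge0$, where $s\ge1$ and $\kappa>1$. If $q<\infty$ and $\kappa(1-s/q)>1$, then
\[
\|v\|_\infty\le C(K,\kappa,s,q)\big(\|\nabla v\|_q+\|\omega v\|_q\big).
\]
\end{lem*}

\begin{proof}
Normalize the last bracket to one and let $1/s'=1/s-1/q$. The assumption for $v^\gamma$ and H\"older's inequality give $\|v\|_{\kappa s\gamma}^\gamma\le K\gamma\|v\|_{(\gamma-1)s'}^{\gamma-1}$. Iterate this with $(\gamma_0-1)s'=q$ and $(\gamma_{j+1}-1)s'=\kappa s\gamma_j$, starting from $\|v\|_q\le1$. The $\gamma_j$ grow geometrically, so $\prod_j(K\gamma_j)^{1/\gamma_j}$ converges.
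\end{proof}

\section{A criterion for completeness}\label{cr}

In this section $G$ is one of $G^\nabla,G^\cH,G^\Delta$. For smooth $f$ one has $\int\g(\Delta^kh,h)=\|\sigma_g\nabla^kh\|_2^2$, where $\sigma_g\nabla^k$ denotes $\Delta^{k/2}$ or $\nabla\Delta^{(k-1)/2}$. Up to sign, $\sigma_g$ is a contraction with $g$. This formula defines $G^\Delta$ on $\Imm^k$.

\subsection{Smoothness and lower semicontinuity}\label{cr:ls}

\begin{lem*}
$G$ is smooth on $\Imm^k$. Let $c_j$ be paths in a nondegenerate subset of $\Imm^k$ that are bounded in $H^1([0,T],H^k)$. Then a subsequence converges uniformly in $H^{k-1/4}$ to an $H^1$-path $c$ in $\Imm^k$, and on each subinterval the energy of $c$ is at most the lower limit of the energies of $c_j$.
\end{lem*}

\begin{proof}
Let $b$ stand for any smooth function of $(x,f,Tf)$. Then $\nabla h=\hn h+bh$. On tensor fields one has $\nabla=\hn+\Gamma$, where $\Gamma$ and also $\cH$ are of the form $b+b\,\hn^2f$.

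Write $G_f(h,h)=\sum_\alpha\|L_f^\alpha h\|_{L^2}^2$. Each $L^\alpha_f$ is either of the form $b$, or it consists of $h\mapsto\nabla h$, followed by $k-1$ factors $\nabla$ or $\cH\otimes$, followed by a factor $b$. Let $\varepsilon\in\{0,1/4\}$ and $f\in\Imm^{k-\varepsilon}$. Then $\nabla h\in H^{k-1-\varepsilon}$ and $\Gamma,\cH\in H^{k-2-\varepsilon}$. Since $k-1-\varepsilon>m/2$, each of the $k-1$ factors maps $H^s$ to $H^{s-1}$ for $1-\varepsilon\le s\le k-1-\varepsilon$. Thus $f\mapsto L_f^\alpha$ is smooth from $\Imm^{k-\varepsilon}$ to $L(H^k,H^{-\varepsilon})$. The case $\varepsilon=0$ is the first claim.

A subsequence of $c_j$ converges weakly in $H^1([0,T],H^k)$, and by Arzel\`a--Ascoli uniformly in $H^{k-1/4}\subset C^1$. By the case $\varepsilon=1/4$, the fields $L^\alpha_{c_j}\partial_tc_j$ converge weakly to $L_c^\alpha\partial_tc$ in $L^2([0,T],H^{-1/4})$. Weak lower semicontinuity of the $L^2$-norm gives the second claim.
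\end{proof}

\subsection{A tame estimate}\label{cr:ta}

\begin{lem*}
On a nondegenerate subset of $\Imm^k$, the metrics $G^\nabla$ and $G^\cH$ satisfy
\[
\|h\|_{H^k}\le C\|h\|_G+C(1+\|f\|_{H^k})\|h\|_{C^1}.
\]
The same holds for $G^\Delta$ if the maps $Tf$ are also equicontinuous. In particular all three metrics are strong.
\end{lem*}

\begin{proof}
Put $U=Tf$, $V=(h,\hn h)$ and $l=k-1$. By induction, $\nabla^kh-\hn^kh$ is a sum of terms
\[
b\,\hn^{a_1}U\cdots\hn^{a_s}U\,\hn^aV,\qquad a_1+\dots+a_s+a\le l,\quad a<l.
\]
By \eqref{GN} the $L^2$-norm of such a term is at most $C\big((1+\|U\|_{H^l})\|V\|_{L^\infty}\big)^{1-a/l}\|V\|_{H^l}^{a/l}$. Young's inequality gives, for every $\delta>0$,
\[
\|\nabla^kh-\hn^kh\|_{L^2}\le\delta\|h\|_{H^k}+C_\delta(1+\|f\|_{H^k})\|h\|_{C^1}.
\]
This proves the claim for $G^\nabla\le G^\cH$. For $G^\Delta$ one also uses $\|h\|_{H^k}\le C(\|\sigma_g\hn^kh\|_{L^2}+\|h\|_{L^2})$. This follows by freezing coefficients, since the symbol is injective and the coefficients are equicontinuous. Finally, for fixed $f$ the $C^1$-norm can be absorbed by interpolation between $H^k$ and $L^2$. So $G_f$ is equivalent to the $H^k$ inner product.
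\end{proof}

\subsection{The criterion}\label{cr:th}

The metric $G$ is called \emph{fully complete} if the following properties hold.
\begin{enumerate}
\item $(\Imm^k,\dist_G)$ is complete.
\item For $k\le l\le\infty$, every geodesic with initial data in $T\Imm^l$ exists in $\Imm^l$ for all time.
\item Any two points in a component of $\Imm^k$ are joined by a minimizing geodesic.
\item On shape space $\Imm^k/\Diff^k$, the infimum in the distance $\inf_\varphi\dist_G(f_0,f_1\circ\varphi)$ is attained when it is finite. Each component is a complete geodesic metric space.
\item On each ball in shape space, the Fr\'echet distance $\inf_\varphi\sup_x\dist_N\big(f_0(x),f_1(\varphi(x))\big)$ is at most a constant times this distance.
\end{enumerate}

\begin{thm*}
Let $G$ be $G^\nabla$ or $G^\cH$. Assume that for each smooth immersion $f_0$ and each $L>0$ there is a constant $C$ such that
\begin{equation}\label{grad}
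\|\nabla h\|_\infty\le C\|h\|_G
\end{equation}
for all smooth $h$ along all $f$ that are reached from $f_0$ by a smooth path of length at most $L$. Then $G$ is fully complete.
\end{thm*}

\begin{proof}
By \eqref{dg} and \eqref{grad}, the metrics $g$ along such paths are uniformly equivalent to $\hat g$. Their diameters and volumes are therefore controlled, and $\|h\|_\infty\le C(\|\nabla h\|_\infty+\|h\|_2)\le C\|h\|_G$. So the images $f(M)$ stay in a compact set, the paths stay in a nondegenerate set, and $\|h\|_{C^1}\le C\|h\|_G$. Lemma~\ref{cr:ta} gives $\|f_t\|_{H^k}\le C(1+\|f\|_{H^k})\|f_t\|_G$, and Gronwall's inequality bounds $\|f\|_{H^k}$.

Paths in $\Imm^k$ can be approximated by smooth ones, by mollifying and projecting to $N$. Hence every ball in $\Imm^k$ is nondegenerate and bounded in $H^k$, and on it
\begin{equation}\label{ball}
\|h\|_{H^k}\le C\|h\|_G.
\end{equation}

(1) By \eqref{ball} a Cauchy sequence is Cauchy in $H^k$. Its limit is an immersion by nondegeneracy, and the convergence holds for $\dist_G$ because $G$ is strong.

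(2) The case $l=k$ follows from (1). For $l>k$ the argument of Ebin and Marsden \cite{EM} applies. Let $X_1,\dots,X_j$ be smooth vector fields, $j\le l-k$, and let $\varphi_s$ be the composition of their flows at times $s_1,\dots,s_j$. For $(f,h)\in T\Imm^l$, the map $s\mapsto(f,h)\circ\varphi_s$ is $C^j$ into $T\Imm^k$. The exponential map is smooth and commutes with reparametrizations. So $\exp_f(th)\circ\varphi_s$ is $C^j$ in $s$ with values in $H^k$. Differentiating at $s=0$ shows that $\exp_f(th)$ is a smooth curve in $H^l$.

(3) Minimizing sequences of paths of constant speed stay in a ball. Now use \eqref{ball} and lemma~\ref{cr:ls}.

(4) Apply the same argument to paths from $f_0$ to $f_1\circ\varphi_j$ whose lengths tend to the infimum. The $\varphi_j$ are uniformly bi-Lipschitz by nondegeneracy. A subsequence converges uniformly to a homeomorphism $\varphi$, and the limit path ends at $f_1\circ\varphi\in\Imm^k$. Locally $\varphi=(\pi\circ f_1)^{-1}\circ\pi\circ(f_1\circ\varphi)$ for a linear map $\pi:\R^d\to\R^m$. Inverses and compositions of local $H^k$-diffeomorphisms are of class $H^k$ \cite{IKT}, so $\varphi\in\Diff^k$. Thus the infimum is attained, and the limit path projects to a minimizing path. A sequence of shapes with summable successive distances lifts to a Cauchy sequence in $\Imm^k$, which gives completeness.

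(5) Integrate $\|f_t\|_\infty\le C\|f_t\|_G$ along the minimizing path from (4).
\end{proof}

\section{Unweighted Sobolev metrics}\label{nc}

In this section \eqref{grad} is proven for $G=G^\nabla$. Without weights there is no a priori bound on the mean curvature, so the Sobolev constant of $(M,g)$ is controlled directly. The idea of following a variational constant along a path of metrics comes from Ricci flow \cite{Per,Zhang}.

There are three steps. First, a Sobolev inequality at scale $r$ is shown to bound $\nabla^2h$ by $1/r$, up to a small remainder. Second, the variation of the Sobolev constant at a scale $\sqrt\tau\le r$ is shown to have the size of $\sqrt\tau\,\nabla^2h$. Third, these facts imply that $r$ decays at most exponentially in the length of the path.

\subsection{Setting}\label{nc:se}

A surface $f':M'\to N'$ is replaced by $f'\times\operatorname{Id}:M'\times S^1\to N'\times S^1$, and a field $h'$ by $(h',0)$. This preserves $|\nabla^jh'|$ and multiplies lengths by a constant. So it suffices to work under the following assumption.

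\begin{ass*}
$m=3$, and one of two cases holds:
\begin{itemize}
\item[(I)] All immersions and vector fields are of this product form. Then put $W=|\nabla h|+|\nabla^2h|$.
\item[(II)] $N=\R^n$. Then put $W=|\nabla^2h|$.
\end{itemize}
\end{ass*}

For $\tau>0$ define
\[
E_\tau(v)=\int\big(\tau|\nabla v|^2+v^2\big),\qquad \mu(g,\tau)=\inf_{v\neq0}\frac{E_\tau(v)}{\|v\|_4^2}.
\]
For $c>0$ and $0<r\le1$, the metric $g$ is called \emph{$c$-noncollapsed at scale $r$} if $\mu(g,\tau)\ge c\tau^{3/4}$ for all $\tau\le r^2$. In this section, constants $C$ depend only on $c$, $k$ and $N$.

\subsection{The Sobolev inequality at scale $r$}\label{nc:so}

\begin{lem*}
If $g$ is $c$-noncollapsed at scale $r$, then all Lipschitz functions $v$ satisfy
\[
\|v\|_6\le C\,\mathcal N(v),\qquad\text{where }\ \mathcal N(v)^2=\|\nabla v\|_2^2+r^{-2}\|v\|_2^2.
\]
\end{lem*}

\begin{proof}
This is the truncation method of \cite{BCLS}. The choice $\tau=\|v\|_2^2/\mathcal N(v)^2\le r^2$ gives $\|v\|_4^4\le C\|v\|_2\,\mathcal N(v)^3$. For $v\ge0$ and $j\in\mathbb Z$, apply this to $v_j=\min\big((v-2^j)_+,2^j\big)$. With $a_j=2^{6j}\Vol\{v>2^j\}$ one gets $a_{j+1}\le Ca_j^{1/2}\mathcal N(v_j)^3$. Since $\sum\mathcal N(v_j)^2\le\mathcal N(v)^2$, the Cauchy--Schwarz inequality yields $\sum a_j\le C(\sum a_j)^{1/2}\mathcal N(v)^3$. Finally $\|v\|_6^6\le C\sum a_j$.
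\end{proof}

\subsection{Two inequalities from the geodesic flow}\label{nc:gf}

The next lemma holds on every closed Riemannian manifold, with a constant depending only on the dimension.

\begin{lem*}
Let $\psi\in C^\infty(M)$, $w=|\nabla^2\psi|$ and $\mathcal E=\int w\,|\nabla^3\psi|$. For every $b>0$ and every interval $J$,
\[
\int_{\{|d\psi|<b\}}w^3\le Cb\,\mathcal E,\qquad \int_{\{\psi\in J\}}|d\psi|\,w^2\le C|J|\,\mathcal E.
\]
\end{lem*}

\begin{proof}
On the unit tangent bundle put $p_j(\xi)=\nabla^j\psi(\xi,\dots,\xi)$. The geodesic vector field $X$ satisfies $Xp_j=p_{j+1}$ and preserves the Liouville measure, with respect to which the integrals in this proof are taken.

Let $F(s)=\max(-b,\min(s,b))$. Integrating $X\big(F(p_1)\,p_2|p_2|\big)$ gives
\[
\int_{\{|p_1|<b\}}|p_2|^3\le2b\int|p_2p_3|.
\]
Let $\Phi'=1_J$ and $|\Phi|\le|J|/2$. Integrating $X\big(\Phi(p_0)\,b^{-1}F(p_1)\,p_2^2\big)$ gives
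\[
\int_{\{p_0\in J\}}\frac{p_1F(p_1)}{b}\,p_2^2\le\frac{|J|}2\Big(\frac1b\int_{\{|p_1|<b\}}|p_2|^3+2\int|p_2p_3|\Big)\le2|J|\int|p_2p_3|.
\]
As $b\to0$, the integrand on the left increases to $|p_1|p_2^2$.

It remains to integrate over the fibers. The averages of $|p_2|^3$ and $|p_1|p_2^2$ over a unit sphere are at least a constant times $w^3$ and $|d\psi|w^2$, respectively. This follows from homogeneity and compactness, because a product of nonzero homogeneous polynomials does not vanish identically on the sphere.
\end{proof}

\subsection{The size of the Hessian}\label{nc:he}

Lemma~\ref{nc:so} alone bounds the averages of $W$ at scale $r$ by $r^{-3/2}$. This has to be improved to $r^{-1}$.

\begin{lem*}
If $g$ is $c$-noncollapsed at scale $r$ and $\|h\|_G\le1$, then there is a Lipschitz function $w'\ge0$ with
\[
W\le C/r+w',\qquad\|w'\|_6+\|\nabla w'\|_2\le C.
\]
\end{lem*}

\begin{proof}
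In case (I) let $w=W$. In case (II) let $w=|\nabla^2\psi|$ for a component $\psi$ of $h$; it suffices to treat each component. By \eqref{interp}, $\|w\|_2+\|\nabla w\|_2\le C$, and in case (II) also $\mathcal E\le C$. For $\lambda>0$ let $U_\lambda=\{\lambda/2\le w\le4\lambda\}$.

\emph{Step 1.} There are finitely many Lipschitz functions $\chi_\alpha$ with $\sum\chi_\alpha^2=1$ such that
\begin{equation}\label{cells}
\sum_\alpha|\nabla\chi_\alpha|^2\le Cr^{-2}\ \text{ on }U_\lambda,\qquad
\Vol\big(U_\lambda\cap\{\chi_\alpha\ne0\}\big)\le Cr\lambda^{-2}.
\end{equation}
In case (I), take functions of the circle variable supported on arcs of length at most $2r$. Since $w$ does not depend on this variable and $\Vol(U_\lambda)\le C\lambda^{-2}$, one gets \eqref{cells}.

In case (II), choose a smooth $\chi$ supported in $(-1,1)$ with $\sum_{i\in\mathbb Z}\chi(s-i)^2=1$, and put
\[
\chi_{ij}=\chi\Big(\frac{|d\psi|}{\lambda r}-i\Big)\,\chi\Big(\frac{\psi}{(i+1)\lambda r^2}-j\Big),\qquad i\ge0,\ j\in\mathbb Z.
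\]
At most four supports meet at any point. On $U_\lambda$ one has $|\nabla|d\psi||\le4\lambda$, and on the support of $\chi_{ij}$ one has $|d\psi|<(i+1)\lambda r$. This gives the gradient bound. If $i\le1$, the first inequality of lemma~\ref{nc:gf} with $b=2\lambda r$ bounds the volume by $C\lambda^{-3}\lambda r$. If $i\ge2$, then on the support $|d\psi|\ge(i-1)\lambda r$, and $\psi$ lies in an interval of length $2(i+1)\lambda r^2$. So the second inequality bounds the volume by $Cr\lambda^{-2}$.

\emph{Step 2.} There is a constant $C_1$ such that
\begin{equation}\label{FK}
\|v\|_2\le r\|\nabla v\|_2\qquad\text{if $\lambda\ge C_1/r$ and $v$ is Lipschitz and vanishes outside $U_\lambda$.}
\end{equation}
Indeed, the volumes in \eqref{cells} are then at most $CC_1^{-2}r^3$. H\"older's inequality and lemma~\ref{nc:so} give
\[
\|\chi_\alpha v\|_2^2\le CC_1^{-4/3}\big(r^2\|\nabla(\chi_\alpha v)\|_2^2+\|\chi_\alpha v\|_2^2\big).
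\]
Summing over $\alpha$ yields $\|v\|_2^2\le CC_1^{-4/3}(r^2\|\nabla v\|_2^2+\|v\|_2^2)$. This is \eqref{FK} once $C_1$ is large.

\emph{Step 3.} Let $\eta$ be smooth, supported in $[1/2,4]$ and equal to one on $[1,2]$. For $\lambda_j=2^jC_1/r$ with $j\ge0$, apply \eqref{FK} to $\lambda_j\eta(w/\lambda_j)$:
\[
\int_{\{\lambda_j\le w\le2\lambda_j\}}w^2\le Cr^2\int_{U_{\lambda_j}}|\nabla w|^2.
\]
The sets $U_{\lambda_j}$ have bounded overlap. Thus $w'=(w-C_1/r)_+$ satisfies $\|w'\|_2\le Cr$ and $\|\nabla w'\|_2\le C$. By lemma~\ref{nc:so}, $\|w'\|_6\le C$.
\end{proof}

\subsection{Minimizers}\label{nc:mi}

Since $H^1\subset L^4$ is compact, the infimum $\mu=\mu(g,\tau)$ is attained by a smooth function $u>0$. It can be normalized so that
\begin{equation}\label{EL}
\tau\Delta u+u=u^3,\qquad E_\tau(u)=\int u^4=\mu^2.
\end{equation}
Put $e=\tau|\nabla u|^2+u^2+u^4$, so that $\int e=2\mu^2$. The second inequality below says that $e$ is concentrated at scale $\sqrt\tau$.

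\begin{lem*}
Every Lipschitz function $\phi$ satisfies
\begin{align}
\int e\,\phi^2&\le3\int u^4\phi^2+4\tau\int u^2|\nabla\phi|^2,\label{cacc}\\
\int e\,\phi^2&\le6\tau\int u^2|\nabla\phi|^2\qquad\text{if }\int u^4\phi=0.\label{conc}
\end{align}
If $g$ is $c$-noncollapsed at scale $r$, $\tau\le r^2$ and $\mu\le4c\tau^{3/4}$, then $\|u\|_\infty\le C$.
\end{lem*}

\begin{proof}
Testing \eqref{EL} with $u\phi^2$ gives
\[
E_\tau(u\phi)=\int u^4\phi^2+\tau\int u^2|\nabla\phi|^2.
\]
Together with $|\phi\nabla u|^2\le2|\nabla(u\phi)|^2+2u^2|\nabla\phi|^2$ this proves \eqref{cacc}.

If $\int u^4\phi=0$, expand the inequality $E_\tau(u+su\phi)\ge\mu\|u+su\phi\|_4^2$ to second order in $s$. One gets $E_\tau(u\phi)\ge3\int u^4\phi^2$, that is, $2\int u^4\phi^2\le\tau\int u^2|\nabla\phi|^2$. This proves \eqref{conc}.

For the last claim, pass to the metric $g/\tau$. There $\Delta u+u=u^3$ and $\|u\|_4\le C$, and lemma~\ref{nc:so} holds with $r=1$. Testing with $u^{2\gamma-1}$ for $\gamma\ge1$ gives
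\[
\|u^\gamma\|_6^2\le C\gamma\int u^{2\gamma+2}\le C\gamma\|u\|_4^2\|u^\gamma\|_4^2.
\]
Thus $\|u\|_{6\gamma}\le(C\gamma)^{1/(2\gamma)}\|u\|_{4\gamma}$. Iterate with $\gamma=(3/2)^j$.
\end{proof}

\subsection{Variation of the Sobolev constant}\label{nc:va}

If $e^{-\varepsilon}g\le g'\le e^\varepsilon g$ and $|\log(\tau'/\tau)|\le\varepsilon$, then directly from the definition
\begin{equation}\label{cont}
|\log\mu(g',\tau')-\log\mu(g,\tau)|\le5\varepsilon.
\end{equation}
So $\log\mu(g,\tau)$ is Lipschitz in $t$ along a smooth path of immersions.

\begin{lem*}
Consider a time at which $\mu(g,\tau)$ is differentiable, $g$ is $c$-noncollapsed at scale $r$, $\tau\le r^2$ and $\mu(g,\tau)\le4c\tau^{3/4}$. Then
\[
|\partial_t\log\mu(g,\tau)|\le C_2\,(\sqrt\tau/r)^{1/2}\,\|f_t\|_G,
\]
where $C_2$ depends only on $c$, $k$ and $N$.
\end{lem*}

\begin{proof}
Write $h=f_t$ and assume $\|h\|_G=1$. Let $u$ be a minimizer at the given time. The quotient $E_\tau(u)/\|u\|_4^2$ with $u$ fixed dominates $\mu$ at all times and equals it at the given time. So the derivatives agree, and
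\[
\partial_t\log\mu=\mu^{-2}\int g(\partial_tg,\Theta),\qquad
\Theta=-\tau\,du\otimes du+\Big(\frac\tau2|\nabla u|^2+\frac{u^2}2-\frac{u^4}4\Big)g.
\]
The stress-energy tensor $\Theta$ satisfies $|\Theta|\le Ce$. Its divergence is $(\tau\Delta u+u-u^3)\,du=0$.

There are locally finite families of vector fields $Y_a$ and functions $y_a$ on $N$ with
\[
\sum_aY_a\otimes dy_a=\operatorname{Id}_{TN},\qquad\sum_a\big(|Y_a|^2+|\nabla Y_a|^2+|dy_a|^2\big)\le C.
\]
In case (II) take linear coordinates, so that $\nabla Y_a=0$. In case (I) take a uniformly locally finite cover by normal charts with a uniformly smooth partition of unity \cite[Appendix 1]{Shu}. Multiply the coordinate fields by this partition, and cut off the coordinate functions outside of its supports.

Put $\theta_a=\g(\nabla h,Y_a\circ f)$. Let $\phi_a$ be $y_a\circ f$ minus the constant that makes $\int u^4\phi_a=0$. Then $\sum|\nabla\theta_a|^2\le CW^2$ and $\sum|d\phi_a|^2\le C$. By \eqref{dg}, $\partial_tg=2\sum_a\Sym(\theta_a\otimes d\phi_a)$. Since $\Theta$ is divergence free, partial integration gives
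\[
\Big|\int g(\partial_tg,\Theta)\Big|=2\Big|\sum_a\int\phi_a\,g(\nabla\theta_a,\Theta)\Big|
\le C\Big(\sum_a\int e\,\phi_a^2\Big)^{1/2}\Big(\int e\,W^2\Big)^{1/2}.
\]

By \eqref{conc}, $\sum_a\int e\phi_a^2\le C\tau\int u^2\le C\tau\mu^2$. For the other factor take $w'$ from lemma~\ref{nc:he}. Since $\|u\|_\infty\le C$, one has $\|u\|_6^4\le C\mu^{4/3}\le C\tau$. So \eqref{cacc} gives
\[
\int e\,w'^2\le3\|u\|_6^4\|w'\|_6^2+4\tau\|u\|_\infty^2\|\nabla w'\|_2^2\le C\tau,
\]
and therefore $\int eW^2\le C(\mu^2r^{-2}+\tau)$. Altogether
\[
|\partial_t\log\mu|\le C\big(\sqrt\tau/r+\tau/\mu\big)\le C\big(\sqrt\tau/r+\tau^{1/4}\big).
\]
Both terms are at most $(\sqrt\tau/r)^{1/2}$, because $\sqrt\tau\le r\le1$.
\end{proof}

\subsection{Noncollapsing on metric balls}\label{nc:nc}

\begin{thm*}
For every smooth immersion $f_0$ there are $c,\Lambda>0$ such that the endpoint of any smooth path of length $L$ starting at $f_0$ is $c$-noncollapsed at scale $e^{-\Lambda L}$.
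\end{thm*}

\begin{proof}
By the Sobolev inequality on $(M,f_0^*\g)$ and $\|v\|_4\le\|v\|_2^{1/4}\|v\|_6^{3/4}$, there is $c>0$ such that $f_0^*\g$ is $4c$-noncollapsed at scale one. Take $C_2$ from lemma~\ref{nc:va} and put $\Lambda=2C_2/\log2$. Let $\ell(t)$ be the length of the path up to time $t$, and define
\[
r(t)=e^{-\Lambda\ell(t)},\qquad\sigma(t)=\inf_{\tau\le r(t)^2}\tau^{-3/4}\mu\big(g(t),\tau\big).
\]
By \eqref{cont}, $\sigma$ is continuous, and $\sigma(0)\ge4c$.

Suppose that $\sigma\ge c$ on $[0,T]$. Fix $\tau\le r(T)^2$ and let $\beta(t)=\log\min\big(4c,\tau^{-3/4}\mu(g(t),\tau)\big)$. This function is Lipschitz, with $\beta(0)=\log(4c)$. Lemma~\ref{nc:va} gives
\[
\beta(0)-\beta(T)\le C_2\tau^{1/4}\int_0^Te^{\Lambda\ell/2}\,\ell'\,dt\le\frac{2C_2}\Lambda\Big(\frac{\sqrt\tau}{r(T)}\Big)^{1/2}\le\log2.
\]
Hence $\sigma(T)\ge2c$. By continuity, $\sigma$ can never reach the value $c$.
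\end{proof}

\subsection{Completeness}\label{nc:main}

\begin{thm*}
Let $k\ge3$. Let $m=2$ and $N$ be of bounded geometry, or let $m=3$ and $N=\R^n$. Then the unweighted metric $G^\nabla$ is fully complete. In particular its geodesic equation is globally well-posed on the space of smooth immersions.
\end{thm*}

\begin{proof}
By section~\ref{nc:se} one may assume $m=3$. At the end of a smooth path of length at most $L$, theorem~\ref{nc:nc} shows that lemma~\ref{nc:so} holds with $r=e^{-\Lambda L}$. By \eqref{interp},
\[
\|\nabla h\|_6+\|\nabla^2h\|_6\le Cr^{-1}\|h\|_G.
\]
Lemma~\ref{no:mo} with $s=2$, $\kappa=3$, $q=6$ and $\omega=1/r$ gives $\|\nabla h\|_\infty\le Ce^{2\Lambda L}\|h\|_G$. This is \eqref{grad}, and theorem~\ref{cr:th} applies.
\end{proof}

\section{Metrics weighted by the mean curvature}\label{we}

\subsection{Completeness in all dimensions}\label{we:th}

With weights one can use the inequality of Michael and Simon \cite{MS}, as in \cite{KS,BMW}. In the form due to Hoffman and Spruck \cite{HS} it reads as follows. There are $C,V_0>0$, depending only on $m$ and $N$, such that
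\[
\|v\|_{m/(m-1)}\le C\int\big(|\nabla v|+|\cH|v\big)
\]
for all Lipschitz $v\ge0$ whose support has volume at most $V_0$.

\begin{thm*}
For all $m\ge2$, all $N$ of bounded geometry and all integers $k>m/2+1$, the metric $G^\cH$ is fully complete.
\end{thm*}

\begin{proof}
It will be shown that \eqref{grad} holds with a constant independent of $f$. Let $\omega=1+|\cH|$, $\nu=m+1/2$ and $l=\lfloor m/2\rfloor+1$. Then $l-1<\nu/2<l\le k-1$.

For any Lipschitz $v\ge0$, write $v=(v-s)_++\min(v,s)$ with $s=\|v\|_1/V_0$. The Hoffman--Spruck inequality applies to the first part. The $L^{m/(m-1)}$-norm of the second part is at most $V_0^{-1/m}\|v\|_1$. Interpolating with $L^1$, one gets the case $q=1$ of
\begin{equation}\label{MS}
\|v\|_{q^*}\le C\big(\|\nabla v\|_q+\|\omega v\|_q\big),\qquad1\le q<\nu,\quad\frac1{q^*}=\frac1q-\frac1\nu.
\end{equation}
The other cases follow by applying it to powers of $v$.

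Let $B=\nabla h$ and $Z=\sum_{i=0}^l\|\omega^{l-i}\nabla^iB\|_2$. By \eqref{interp}, $Z\le C\|h\|_{G^\cH}$. Define $q_i$ by $1/q_i=1/2-(l-i)/\nu$ for $1\le i\le l$. For $i<l$, $v=|\nabla^iB|$ and $a=l-i$, H\"older's inequality gives
\[
\|\omega v\|_{q_{i+1}}\le\|\omega^av\|_2^{1/a}\|v\|_{q_i}^{1-1/a}.
\]
By \eqref{MS} and Young's inequality, $\|\nabla^iB\|_{q_i}\le C(\|\nabla^{i+1}B\|_{q_{i+1}}+Z)$. Descending from $i=l$, one obtains $\|\nabla B\|_{q_1}\le CZ$. Since $2\le2l\le q_1$, also $\|\nabla B\|_{2l}\le CZ$. Lemma~\ref{no:mo} with $s=1$, $\kappa=\nu/(\nu-1)$ and $q=2l$ now gives
\[
\|B\|_\infty\le C\big(Z+\|\omega B\|_{2l}\big)\le C\big(Z+\|B\|_\infty^{1-1/l}Z^{1/l}\big).
\]
Hence $\|B\|_\infty\le CZ$, and theorem~\ref{cr:th} applies.
\end{proof}

\section{Metrics induced by the Laplacian}\label{la}

In this section $M$ is a closed surface and $N=\R^n$ with $n\ge3$. The Laplacian does not see harmonic deformations, and such deformations can create branch points.

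\subsection{Branch points at finite distance}\label{la:br}

\begin{lem*}
There is a smooth family of maps $F(t):M\to\R^3$, $0\le t\le t_0$, such that $F(t)$ is an immersion exactly for $t>0$, and $\|\partial_tF\|_{G^\Delta}$ is bounded on $(0,t_0]$ for every order $k$. The Gauss curvature $K$ of $F(t)$ satisfies $\int K^2\to\infty$ as $t\to0$.
\end{lem*}

\begin{proof}
Consider the Enneper surfaces
\[
P_t(z)=\operatorname{Re}\Big(t^2z-\frac{z^3}3,\ i\Big(t^2z+\frac{z^3}3\Big),\ tz^2\Big),\qquad z\in\mathbb C.
\]
They are conformal, with $g=(t^2+|z|^2)^2|dz|^2$ and $K=-4t^2(t^2+|z|^2)^{-4}$. The integral of $K^2$ over a fixed disc is of order $t^{-6}$. The velocity $\partial_tP_t=\operatorname{Re}(2tz,2itz,z^2)$ is harmonic, so $\Delta\partial_tP_t=0$ by conformality. The map $P_0$ is the planar map $-z^3/3$.

Take an embedded sphere of revolution that is flat near both poles, parametrized conformally there, and precompose it with $z\mapsto z^3$. Form the connected sum with an immersion of $M$ at regular points. The result is a map $F(0):M\to\R^3$ that is an immersion except at two points. Near each of them it equals $O_\pm P_0$ up to a translation, in a suitable coordinate $z$ and for some $O_\pm\in O(3)$. With cut-off functions $\chi_\pm$ that are supported in these neighborhoods and equal to one on smaller discs, put
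\[
F(t)=F(0)+\sum_\pm\chi_\pm O_\pm(P_t-P_0).
\]
For small $t>0$ this is an immersion. On the smaller discs $\Delta\partial_tF=0$. Away from the two points, the metrics $g$ are smooth and nondegenerate up to $t=0$. So $\Delta^k\partial_tF$ is uniformly bounded for every $k$, and so are $\partial_tF$ and the volume.
\end{proof}

Taking the product with a fixed immersion of another closed manifold gives such paths of finite length in every dimension $m\ge2$.

\subsection{Estimates away from degenerate immersions}\label{la:es}

Let $G=G^\Delta$ and $k\ge3$. The function
\[
\cD(f)=\|f\|_{W^{2,4}}+\|g^{-1}\|_{L^\infty}
\]
is continuous on $\Imm^{k-1/4}$. Its sublevel sets are nondegenerate, and on them $Tf$ is bounded in $C^{1/2}$.

\begin{lem*}
On $\{\cD\le i\}$ one has $\|h\|_{W^{2,4}}\le C_i\|h\|_G$ and $\|h\|_{H^k}\le C_i(1+\|f\|_{H^k})\|h\|_G$.
\end{lem*}

\begin{proof}
By density one may assume that $f$ and $h$ are smooth. The metric $g$ is uniformly equivalent to $\hat g$, so the Sobolev inequality and the spectral theorem give
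\[
\|\Delta h\|_4\le C_i\big(\|\Delta h\|_2+\|\nabla\Delta h\|_2\big)\le C_i\|h\|_G.
\]
One has $\Delta=-g^{ab}\hn^2_{ab}+b\cdot\hn$, with $g^{ab}$ bounded in $C^{1/2}$ and $b$ bounded in $L^4$. The Calder\'on--Zygmund estimate \cite[Theorem 9.11]{GT} gives
\[
\|h\|_{W^{2,4}}\le C_i\big(\|\Delta h\|_4+\|h\|_{C^1}\big).
\]
The last term is absorbed by interpolation between $W^{2,4}$ and $L^2$. This proves the first claim. The second follows from lemma~\ref{cr:ta}.
\end{proof}

\subsection{Incompleteness}\label{la:th}

In infinite dimensions, metric incompleteness does not imply geodesic incompleteness \cite{Atk}. Here an incomplete geodesic is obtained by minimizing the length needed to leave the space.

\begin{thm*}
Let $M$ be a closed surface, $N=\R^n$ and $k\ge3$.
\begin{enumerate}
\item $(\Imm^k,G^\Delta)$ has a geodesic that starts at a smooth immersion and ceases to exist in finite time. In particular it is not metrically complete.
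\item Shape space contains a set of smooth shapes that is bounded for $G^\Delta$ and unbounded for $G^\nabla$.
\end{enumerate}
\end{thm*}

\begin{proof}
(1) Let $f_0=F(t_0)$. For integers $j>\cD(f_0)$, let $R_j$ be the infimum of the lengths of paths from $f_0$ to $\{\cD\ge j\}$. By lemma~\ref{la:br}, the $R_j$ increase to a finite limit $R$. By lemma~\ref{la:es} there is $\delta_i>0$ such that every path from $\{\cD\le i\}$ to $\{\cD\ge i+1\}$ has length at least $\delta_i$. In particular $R>0$.

Choose paths $c_j$ of speed at most one that start at $f_0$ and reach $\{\cD\ge j\}$ by time $R+1/j$. For $T<R$ take $i$ with $R_i>T$. Then all $c_j$ stay in $\{\cD<i\}$ up to time $T$. By lemma~\ref{la:es} and Gronwall's inequality they are bounded in $H^1([0,T],H^k)$. By lemma~\ref{cr:ls}, a diagonal subsequence converges locally uniformly in $H^{k-1/4}$ to a path $c:[0,R)\to\Imm^k$ of speed at most one.

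For $j>i>\cD(f_0)$, the path $c_j$ meets $\{\cD=i\}$ no later than at time $R+1/j-\delta_i$. So $c$ meets $\{\cD=i\}$ at a time $t_i$ with $R_i\le t_i\le R-\delta_i$. Thus $c$ has no continuous extension to time $R$.

Suppose that $\dist_G(f_0,c(T))\le T-\eta$ for some $T<R$ and $\eta>0$. Then $R_i\le t_i-\eta\le R-\eta$ for all large $i$, which is impossible. So $c$ is a minimizing curve of unit speed, and hence a geodesic.

(2) The shapes $F(t)$ form a bounded set for $G^\Delta$. By theorem~\ref{nc:main} and the proof of theorem~\ref{cr:th}, balls for $G^\nabla$ are nondegenerate and bounded in $H^3\subset W^{2,4}$. By the Gauss equation, $\int K^2$ is bounded on them. This integral is invariant under reparametrizations, and it is unbounded along $F(t)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Atk} C. J. Atkin. Geodesic and metric completeness in infinite dimensions. \emph{Hokkaido Math. J.} 26 (1997), 1--61.
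\bibitem{BCLS} D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste. Sobolev inequalities in disguise. \emph{Indiana Univ. Math. J.} 44 (1995), 1033--1074.
\bibitem{BHM11} M. Bauer, P. Harms and P. W. Michor. Sobolev metrics on shape space of surfaces. \emph{J. Geom. Mech.} 3 (2011), 389--438.
\bibitem{BHM20} M. Bauer, P. Harms and P. W. Michor. Fractional Sobolev metrics on spaces of immersions. \emph{Calc. Var. Partial Differential Equations} 59 (2020), no. 62.
\bibitem{BHeM} M. Bauer, P. Heslin and C. Maor. Completeness and geodesic distance properties for fractional Sobolev metrics on spaces of immersed curves. \emph{J. Geom. Anal.} 34 (2024), no. 214.
\bibitem{BMM23} M. Bauer, C. Maor and P. W. Michor. Sobolev metrics on spaces of manifold valued curves. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 24 (2023), 1895--1948.
\bibitem{BMW} M. Bauer, C. Maor and B. Wirth. Completeness of reparametrization-invariant Sobolev metrics on the space of surfaces. arXiv:2512.01566.
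\bibitem{BH} A. Behzadan and M. Holst. Multiplication in Sobolev spaces, revisited. \emph{Ark. Mat.} 59 (2021), 275--306.
\bibitem{Bru} M. Bruveris. Completeness properties of Sobolev metrics on the space of curves. \emph{J. Geom. Mech.} 7 (2015), 125--150.
\bibitem{BMM14} M. Bruveris, P. W. Michor and D. Mumford. Geodesic completeness for Sobolev metrics on the space of immersed plane curves. \emph{Forum Math. Sigma} 2 (2014), e19.
\bibitem{EM} D. G. Ebin and J. Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math.} 92 (1970), 102--163.
\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic partial differential equations of second order.} Springer, 2001.
\bibitem{Harms} P. Harms. \emph{Sobolev metrics on shape space of surfaces.} PhD thesis, University of Vienna, 2010. arXiv:1211.3515.
\bibitem{HS} D. Hoffman and J. Spruck. Sobolev and isoperimetric inequalities for Riemannian submanifolds. \emph{Comm. Pure Appl. Math.} 27 (1974), 715--727; correction, 28 (1975), 765--766.
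\bibitem{IKT} H. Inci, T. Kappeler and P. Topalov. On the regularity of the composition of diffeomorphisms. \emph{Mem. Amer. Math. Soc.} 226 (2013), no. 1062.
\bibitem{KS} E. Kuwert and R. Sch\"atzle. Gradient flow for the Willmore functional. \emph{Comm. Anal. Geom.} 10 (2002), 307--339.
\bibitem{Lang} S. Lang. \emph{Fundamentals of differential geometry.} Springer, 1999.
\bibitem{MS} J. H. Michael and L. M. Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.} 26 (1973), 361--379.
\bibitem{Per} G. Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.
\bibitem{RHMC} S. Regmi, E. Hartman, A. Mang and N. Charon. Numerical integration of geodesic shooting equations for invariant Sobolev metrics on curve and surface spaces. arXiv:2612.39879.
\bibitem{Shu} M. A. Shubin. Spectral theory of elliptic operators on non-compact manifolds. \emph{Ast\'erisque} 207 (1992), 35--108.
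\bibitem{Zhang} Q. S. Zhang. A uniform Sobolev inequality under Ricci flow. arXiv:0706.1594.
\end{thebibliography}

\end{document}
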